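\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{exa}[teo]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\coker}{coker}
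\DeclareMathOperator{\Ch}{Ch}

\begin{document}
\title{Blowups and colliding points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $(X,L)$ be a polarised manifold with a constant scalar curvature K\"ahler metric. We give a necessary and sufficient condition for the blowup of $X$ at an arbitrary finite set of points to carry such a metric, when the exceptional divisors are small. It is a Hilbert--Mumford criterion for $\Aut(X,L)$, in which every collision of the points makes a strictly destabilising local contribution. For a K\"ahler--Einstein manifold and exceptional divisors of equal size it reduces to Chow polystability of the points.
\end{abstract}

\section{Introduction}\label{intro}

This paper is about constant scalar curvature K\"ahler (cscK) metrics on the blowup of a cscK manifold at finitely many points. We characterise their existence, in rational classes making the exceptional divisors small, with no assumption on the position of the points (Theorem \ref{main}).

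Let $(X,L)$ be a polarised manifold of dimension $n\ge2$ such that $c_1(L)$ contains a cscK metric. Let $Y$ be the blowup of $X$ at distinct points $p_1,\dots,p_m$, and for small positive rational numbers $\eps_i$ put
\[D=L-\sum_i\eps_iE_i,\qquad \eps=\max_i\eps_i,\qquad S=-n\,\frac{K_Y\cdot D^{n-1}}{D^n}.\]

Suppose for a moment that $\eps_i=sa_i$ with $s\to0$. Arezzo and Pacard \cite{AP1,AP2} construct a cscK metric in $c_1(D)$ when the cycle $\sum a_i^{n-1}p_i$ is balanced and satisfies two genericity conditions. These hypotheses were weakened, in the setting of extremal metrics, in \cite{APS,Sz1}, and centres invariant under a maximal torus are treated in \cite{BJT}. In the other direction, Stoppa \cite{St} showed that the Chow weight of the cycle is the first term in an expansion of the Donaldson--Futaki invariant of the blowup. Thus $(Y,D)$ is K-unstable if the cycle is Chow unstable; see \cite{DV} for other centres.

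For a strictly semistable cycle the answer depends on the terms which Stoppa's expansion leaves undetermined. The case $m=1$ was settled by Sz\'ekelyhidi \cite{Sz2} for $n\geq3$ and by Dervan and Sektnan \cite{DS} in general. When $m>1$ a one-parameter subgroup (1-PS) can make the points \emph{collide}, and then the limit is not a blowup of $X$ at distinct points. We will see that collisions contribute at exactly the first undetermined order.

To state the result, fix a torus $T\subset\Aut(X,L)$ which is either trivial or maximal among the tori fixing all the $p_i$. \emph{All 1-PS of $\Aut(X,L)$ are assumed to commute with $T$.} Choose a conjugation invariant norm on 1-PS, and let $\|\alpha\|_T$ be the infimum of $|\alpha-\beta|$ over the rational 1-PS $\beta$ of $T$.

A 1-PS $\alpha$ defines a compactified product test configuration $\cX_\alpha\to\PP^1$, equal to $X\times\C$ over $\C$. The curves $t\mapsto(\alpha(t)p_i,t)$ extend to sections $\sigma_i$. Let $\cL$ be the extension of $L$ to a $\mathbb{Q}$-line bundle with $\cL^{n+1}=0$, and let $\cK=K_{\cX_\alpha/\PP^1}$. The numbers
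\[\ell_i=\cL\cdot\sigma_i,\qquad k_i=\cK\cdot\sigma_i\]
are the Mumford weights of $p_i$ for $L$ and $K_X$. With these signs the Chow weight is $\Ch(\alpha)=\sum a_i^{n-1}\ell_i$, and semistability means $\Ch\ge0$. Put
\begin{equation}\label{F}
F(\alpha)=\sum_i\big(n(n-1)-S\eps_i\big)\eps_i^{n-1}\ell_i+\sum_i\Big(n-2-\frac{S\eps_i}{n+1}\Big)\eps_i^nk_i.
\end{equation}
In the absence of collisions this is the Futaki invariant of the blowup at the limit points (compare \cite{Sz1,Sz2}).

Let $\cI_i$ be the ideal of $\sigma_i$ and $\cI=\bigcap\cI_i$. Let $Z_0\subset X$ be the flat limit of the reduced scheme $\{\alpha(t)p_i\}$, and let $d_{ii'}$ be the order of contact of $\sigma_i$ and $\sigma_{i'}$, that is the colength of $\cI_i+\cI_{i'}$. Fix a point $q$ of $Z_0$, and let $\cO$ be the local ring of $X\times\C$ at $(q,0)$. A \emph{local datum} at $q$ is a finite, possibly empty, set of $T\times\C^*$-invariant divisorial valuations $v_j$ centred at $(q,0)$ and scaled so that $v_j(t)=1$, together with numbers
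\[0\le w_j\le\sqrt\eps\;v_j(\cI).\]
Let $A_j$ be the log discrepancy of $v_j$ for the pair $(X\times\C,X\times\{0\})$. Consider
\[\fa_r=\Big\{f\in\bigcap_i\cI_i^{\lceil r\eps_i\rceil}:v_j(f)\ge rw_j\text{ for all }j\Big\},\qquad
e_r:\cO/\fa_r\to\bigoplus_i\cO/\cI_i^{\lceil r\eps_i\rceil},\]
\[R=\lim_{r\to\infty}\frac{n!}{r^{n+1}}\big(\dim\coker e_r-\dim\ker e_r\big).\]
The limit exists and is a $C^1$ function of the $\eps_i$ and $w_j$ (Lemma \ref{formula}). The \emph{collision term} at $q$ is the supremum over local data
\begin{equation}\label{kappa}
\kappa_q(\alpha)=\sup\Big\{(n-1)\sum_i\frac{\partial R}{\partial\eps_i}+\sum_jA_j\frac{\partial R}{\partial w_j}-SR\Big\}.
\end{equation}
It depends on the global geometry only through the number $S$. The weight in our criterion is
\[W(\alpha)=F(\alpha)-\kappa(\alpha),\qquad\kappa(\alpha)=\sum_q\kappa_q(\alpha).\]
The following results are proved in section \ref{weight}.

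\begin{teo}\label{main}
There is $\eps_0>0$, depending only on $(X,L)$ and $m$, such that the following hold whenever $\eps<\eps_0$.
\begin{enumerate}
\item[(i)] Take $T$ trivial. Then $(Y,D)$ is K-semistable if and only if $W(\alpha)\ge0$ for every 1-PS $\alpha$.
\item[(ii)] Take $T$ maximal. Then $c_1(D)$ contains a cscK metric if and only if there is $\delta>0$ such that $W(\alpha)\ge\delta\|\alpha\|_T$ for every 1-PS $\alpha$.
\end{enumerate}
\end{teo}

Recall that a finite scheme is \emph{curvilinear} at a point if it lies on a smooth curve there. This is automatic when its length at the point is at most $2$.

\begin{teo}\label{collision}
Let $\eps<\eps_0$. In (i) and (ii), $i<i'$ range over the points with limit $q$. The constant $C$ depends only on $(X,L)$ and $m$.
\begin{enumerate}
\item[(i)] If $Z_0$ is curvilinear at $q$, then $\kappa_q=\sum d_{ii'}\,f(\eps_i,\eps_{i'})$, where $f$ is the symmetric function given for $a\ge b$ by
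\[f(a,b)=(n-1)b^{n-1}\big(na-(n-2)b\big)-Sb^n\Big(a-\frac{n-1}{n+1}b\Big).\]
In particular $\kappa_q=0$ if only one point tends to $q$.
\item[(ii)] For an arbitrary collision,
\[\eps^{-1}\max\big(d_{ii'}\min(\eps_i,\eps_{i'})^{n+1}\big)\le\kappa_q\le C\eps^n\max d_{ii'}.\]
\item[(iii)] If $\alpha$ and $\beta$ commute then $|\kappa(\alpha)-\kappa(\beta)|\le C\eps^n|\alpha-\beta|$.
\end{enumerate}
\end{teo}

\begin{rem}
For $\eps_i=sa_i$ we get $W=n(n-1)s^{n-1}\Ch+O(s^n)$, which agrees with the expansion in \cite{St} after rescaling. Note also that $\eps_0$ depends neither on the distances between the points nor on the ratios of the $\eps_i$.
\end{rem}

\begin{cor}\label{null}
Let $\eps_i=sa_i$, with $s$ small in terms of $X$, $L$ and the $a_i$, and take $T$ maximal. Then $c_1(D)$ contains a cscK metric if and only if $\sum a_i^{n-1}p_i$ is Chow semistable and the inequality in Theorem \ref{main}(ii) holds for the 1-PS of Chow weight zero.

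Suppose that $Z_0$ is curvilinear for each of these 1-PS. Then the inequality may be replaced by the condition that $W(\alpha)\ge0$, with equality only if $\alpha$ lies in $T$. Moreover a cscK metric exists if and only if $(Y,D)$ is K-polystable.
\end{cor}

\begin{cor}\label{equal}
Let the $\eps_i$ be equal and small. If $n=2$, or if $c_1(X)$ is a multiple of $c_1(L)$, then $c_1(D)$ contains a cscK metric if and only if $(Y,D)$ is K-polystable. In the second case this happens if and only if $\sum p_i$ is Chow polystable.
\end{cor}

\begin{exa}
\textit{Projective space.} In a hyperplane $\Pi\subset\PP^n$ take points with weights $c_i$, such that $\sum c_i^{n-1}=2n$ and $\sum c_i^{n-1}p_i$ is Chow stable in $\Pi$. Add two points of weight $1$ outside $\Pi$. The resulting cycle is semistable but not polystable, and $T$ is trivial. The nontrivial 1-PS of Chow weight zero fix $\Pi$ pointwise and contract its complement to a point, so the last two points collide. For a primitive one, $\ell_i=-\frac1{n+1}$ on $\Pi$, $\ell_i=\frac n{n+1}$ off $\Pi$, $k_i=-(n+1)\ell_i$, and the order of contact is $1$. Since $S=n(n+1)+O(s)$,
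\[W=2(n-1)\Big(\sum c_i^n-2n-1\Big)s^n+O(s^{n+1}).\]
So for small $s$ the blowup is cscK if $\sum c_i^n>2n+1$ and K-unstable if $\sum c_i^n<2n+1$. Ignoring the collision would put the threshold at $2n$.
\end{exa}

\begin{rem}
For collisions which are not curvilinear we have no closed formula for $\kappa_q$, and we do not know whether the supremum in \eqref{kappa} is attained by a test configuration. So, outside the cases in the corollaries, we do not prove that K-polystability in its non-uniform form gives a cscK metric. For general manifolds see the discussion of Liu's example in \cite{TZ}.
\end{rem}

The proof uses no gluing. Its analytic input is the Yau--Tian--Donaldson correspondence of Li \cite{Li1}, Boucksom--Jonsson \cite{BJ3} and Trusiani \cite{Tr}, recalled in Theorem \ref{ytd}; the last two are recent preprints. Following \cite{BJ2} we describe a degeneration of $Y$ by a measure on divisorial valuations. We show that, with arbitrarily small loss in the Mabuchi functional, its mass can be moved to the central fibre of some $\cX_\alpha$, except for a small part over the collisions. The main estimate, Lemma \ref{key}, was suggested by the auxiliary Monge--Amp\`ere equations of Chen--Cheng \cite{CC}. The use of the positivity of $-K_{Y/X}$ in Lemma \ref{small} comes from \cite{BJT}, and the finite difference in Lemma \ref{large} is related to the quantised energy of \cite{DZ}. The empty local datum gives the $\beta$-invariant of \cite{DL}.

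\medskip\noindent\textbf{Notation.} Pullback maps are omitted. We write $V=L^n$ and $S_0=-nK_X\cdot L^{n-1}/V$. Unless stated otherwise $C$ is a positive constant depending only on $(X,L)$ and $m$, which may change from line to line, and $\eps$ is small in terms of these data. Inequalities between vectors are componentwise, and $|\mu|=\sum\mu_j$.

\section{Models and their volumes}\label{models}

A \emph{model} is a smooth projective variety $\cY$ with a $T\times\C^*$-equivariant morphism to $Y\times\PP^1$ which is an isomorphism away from $t=0$, and whose central fibre
\[\cY_0=\sum_{j=0}^NG_j,\qquad G_j=b_j\Gamma_j,\]
has simple normal crossing support. Put $v_j=\ord_{\Gamma_j}/b_j$. We identify $v_j$ with its restriction to the function field of $X$, which determines it. Let $\cE_i$ be the strict transform of $E_i\times\PP^1$.

Every class in $N^1(\cY)_\R$ has the form $B=B_Y+\sum x_jG_j$ with $B_Y\in N^1(Y)_\R$. If $B_Y$ is big and all $x_j>0$, the decomposition of sections into $\C^*$-eigenspaces gives
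\begin{equation}\label{layer}
\frac{\vol(B)}{n+1}=\int_0^\infty\vol\big(B_Y;\ v_j\ge y-x_j\text{ for all }j\big)\,dy.
\end{equation}
Hence, whenever $B_Y$ is big,
\[\Phi(B)=\frac{\vol(B+c\cY_0)}{n+1}-c\vol(B_Y)\]
is independent of $c>-\min x_j$. The same decomposition shows that the negative part of $B+c\cY_0$ in the divisorial Zariski decomposition \cite{Na} is independent of such $c$. It is vertical if $B_Y$ is nef. We call $B$ \emph{tight at $j$} if $\Gamma_j$ does not occur in it, and \emph{tight} if this holds for all $j$. Tightness at $j$ is preserved by sums and limits.

By \cite{BFJ1}, $\Phi$ is $C^1$; it is homogeneous of degree $n+1$. We write $\br B\cdot B'$ for its derivative at $B$ in the direction $B'$. If $B$ is relatively nef then $B+c\cY_0$ is nef, so $\br B\cdot B'=B^n\cdot B'$. For a prime divisor $\Gamma$, the number $\br B\cdot\Gamma$ is the restricted volume of $B+c\cY_0$ along $\Gamma$, minus $c$ times the derivative of $\vol$ at $B_Y$ in the direction $\Gamma_Y$. In particular the \emph{masses}
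\[\mu_j(B)=\br B\cdot G_j\]
are nonnegative, with sum $\vol(B_Y)$. The monotonicity and log concavity of restricted volumes \cite{ELMNP} give the following properties. (In the borderline cases add a small ample class and use continuity.)
\begin{enumerate}
\item[(V1)] If $\mu_j(B)>0$ then $B$ is tight at $j$.
\item[(V2)] Adding a relatively nef class, or an effective divisor not containing $\Gamma_j$, preserves tightness at $j$ and does not decrease $\mu_j$.
\item[(V3)] If $B,B'$ are tight at $j$ then $\mu_j(B+B')^{1/n}\ge\mu_j(B)^{1/n}+\mu_j(B')^{1/n}$.
\item[(V4)] Let $B_Y=D$, let $\Gamma$ be a horizontal prime divisor, and let $B'=B+\sum x_jG_j$. Then $|\br{B'}\cdot\Gamma-\br B\cdot\Gamma|\le n(D^{n-1}\cdot\Gamma_Y)\max|x_j|$.
\end{enumerate}

\begin{lemma}\label{concave}
The function $\Phi$ is concave in the vertical directions. Neither $\Phi(B)$ nor $\br B$ changes if we subtract the vertical negative part of $B$, or if we add an effective vertical divisor supported on components of mass zero.
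\end{lemma}
\begin{proof}
On bounded sets of vertical directions $(c\vol(B_Y)+\Phi)^{1/(n+1)}$ is concave for large $c$. Expanding as $c\to\infty$ gives the first claim. Both operations preserve $\Phi$, the second by concavity and monotonicity. For $\Delta$ effective and vertical the function $\Phi(\,\cdot+\Delta)-\Phi$ is nonnegative, so its differential vanishes wherever it vanishes.
\end{proof}

We now single out the component $G_0$. From here on vectors are indexed by $j=1,\dots,N$, and $wG=\sum_{j\ge1}w_jG_j$. The next lemma is a finite dimensional form of the non-Archimedean Calabi--Yau theorem \cite{BFJ2}.

\begin{lemma}\label{MA}
Let $\Lambda$ be a class with $\Lambda_Y$ nef and big, and let $\mu\ge0$ satisfy $|\mu|\le\vol(\Lambda_Y)$. There is a unique $w=w_\Lambda(\mu)$ such that $\Lambda-wG$ is tight with mass vector $\mu$, and it is continuous in $\mu$. If $\Lambda-w'G$ is tight with mass vector $\ge\mu$, then $w'\ge w$.
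\end{lemma}
\begin{proof}
Put $\mu_0=\vol(\Lambda_Y)-|\mu|$. The concave function $\Phi(\Lambda_Y+\sum_{j\geq0} x_jG_j)-\sum_{j\geq0}\mu_jx_j$ is unchanged by adding multiples of $\cY_0$, and does not decrease when the negative part is subtracted. Tightness at $j$ bounds $x_j-x_l$ above by the supremum of $v_l$ on effective divisors in the class $\Lambda_Y$. So the tight classes form a compact set modulo $\cY_0$, and there is a tight maximiser. It has the required masses.

Any two solutions are maximisers, so $\Phi$ is affine on the segment joining them. After adding a multiple of $\cY_0$ to one of them it is constant there. By \cite{LX}, equality in the Brunn--Minkowski inequality for two big classes forces their positive parts to be proportional. Here the volumes agree and the negative parts vanish, so the classes are equal. This proves uniqueness, and continuity follows by compactness.

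Finally, by (V2) the class $\Lambda-\min(w,w')G$ is tight and has mass at least $\mu_j$ for every $j\ge0$. The total mass is fixed, so equality holds, and $\min(w,w')=w$ by uniqueness.
\end{proof}

It follows that $w_\Lambda(\mu)$ is nondecreasing in $\mu$ and, using (V3), that
\begin{equation}\label{subadd}
w_{\Lambda+\Lambda'}(\mu+\mu')\le w_\Lambda(\mu)+w_{\Lambda'}(\mu'),\qquad w_{c\Lambda}(c^n\mu)=c\,w_\Lambda(\mu).
\end{equation}
The maximum
\begin{equation}\label{legendre}
g_\Lambda(\mu)=\max_{w}\big(\mu\cdot w+\Phi(\Lambda-wG)-\Phi(\Lambda)\big)
\end{equation}
is attained at $w_\Lambda(\mu)$, which is therefore the gradient of the convex function $g_\Lambda$.

\begin{lemma}\label{key}
Let $\Lambda$ and $\Theta=\lambda\Lambda-K$ be classes with $\Lambda_Y,\Theta_Y$ nef and big. Let $c>0$ and $0\le\mu'\le\mu$, with $|\mu|\le\vol(\Lambda_Y)$ and $c^n|\mu|\le\vol(\Theta_Y)$. Put $\nu=\mu-\mu'$, $\mu(\tau)=\mu'+\tau\nu$ and $B_\tau=\Lambda-w_\Lambda(\mu(\tau))G$. Then
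\[\Big[\br{B_\tau}\cdot K+n(c-\lambda)\Phi(B_\tau)\Big]_{0}^{1}\ge\int_0^1\nu\cdot\Big(\lambda w_\Lambda(\mu(\tau))-w_\Theta(c^n\mu(\tau))\Big)d\tau.\]
\end{lemma}
\begin{proof}
Fix $0\le a<b\le1$, and put $\bar w=w_\Theta(c^n\mu(b))$ and $P=\Theta-\bar wG$. By (V3), for $\tau\le b$, $h>0$ and $j\ge1$,
\[\mu_j(B_\tau+hP)\ge(1+ch)^n\mu_j(B_\tau).\]
Integrating along the continuous nondecreasing path $w_\Lambda(\mu(\tau))$ gives
\[\Phi(B_a+hP)-\Phi(B_b+hP)\ge(1+ch)^n\big(\Phi(B_a)-\Phi(B_b)\big).\]
Differentiate at $h=0$. Since $\br{B_\tau}\cdot P=\br{B_\tau}\cdot\Theta-\mu(\tau)\cdot\bar w$, we find
\[\big[\br{B_\tau}\cdot\Theta-nc\,\Phi(B_\tau)\big]_a^b\le(b-a)\,\nu\cdot\bar w.\]
Summing over finer and finer partitions of $[0,1]$ gives
\[\big[\br{B_\tau}\cdot\Theta-nc\,\Phi(B_\tau)\big]_0^1\le\int_0^1\nu\cdot w_\Theta(c^n\mu(\tau))\,d\tau.\]
By Euler's identity $\br{B_\tau}\cdot\Lambda-n\Phi(B_\tau)=g_\Lambda(\mu(\tau))+\Phi(\Lambda)$, so
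\[\big[\br{B_\tau}\cdot\Lambda-n\Phi(B_\tau)\big]_0^1=\int_0^1\nu\cdot w_\Lambda(\mu(\tau))\,d\tau.\]
Multiply this by $\lambda$ and subtract the previous inequality.
\end{proof}

\section{Models coming from one-parameter subgroups}\label{subgroups}

A class $B$ with $B_Y=D$ defines a filtration of the section ring of $(Y,D)$, as in \eqref{layer}, and hence a non-Archimedean potential $\varphi_B$. By \cite[Theorem 1.1]{Li2} its Monge--Amp\`ere measure is $\sum_{j\ge0}\mu_j(B)\delta_{v_j}$, and its Mabuchi functional is
\[M(B)=\br B\cdot\big(K_{\cY/\PP^1}+\cY_{0,\mathrm{red}}-\cY_0\big)+S\Phi(B).\]
(We do not divide by the volume. Real coefficients are allowed by continuity.) For a test configuration with reduced central fibre $M$ is a positive multiple of the Donaldson--Futaki invariant, and K-semistability and K-polystability can be defined using $M$ \cite{BHJ}.

Likewise a class with $B_Y=L$ defines a potential for $(X,L)$, with measure $\sum\mu_j(B)\delta_{v_j}$ and Mabuchi functional $M_X(B)$. To compute these, use a model of $X$ which contains the $v_j$ and give its other components large coefficients; by \eqref{layer} this does not affect $\Phi$.

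Pulling back to a higher model changes none of these quantities. The base change $t\mapsto t^e$ multiplies 1-PS, valuations, $\Phi$ and $M$ by $e$ and preserves masses. All our inequalities are homogeneous in this sense, so we may treat rational 1-PS as integral ones.

Given $\alpha$, we use models which dominate $\cX_\alpha$ and on which $\cI$ is invertible, and we let $G_0$ be the strict transform of the central fibre of $\cX_\alpha$. Write $v_\alpha=v_0$. Let $A^\alpha(v)$ be the log discrepancy of $v$ for $\cX_\alpha$ paired with its central fibre, and put
\[A_j=A^\alpha(v_j),\qquad u_j=v_j(\cI),\qquad\cD=\cL-\sum\eps_i\cE_i.\]
Then $A_0=u_0=0$, and $A_j>0$ for $j\ge1$. If $B$ has mass vector $\mu$, the two functionals become
\begin{equation}\label{M}
\begin{aligned}
M(B)&=A\cdot\mu+\br B\cdot\Big(\cK+(n-1)\sum\cE_i\Big)+S\Phi(B),\\
M_X(B)&=A\cdot\mu+\br B\cdot\cK+S_0\Phi(B).
\end{aligned}
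\end{equation}
The Futaki invariant of $X$ vanishes, that is $\cL^n\cdot\cK=0$.

Fix $\lambda_0\ge|S_0|+1$ and $C_0$ such that
\[\cH=\lambda_0\cL-\cK,\qquad\cH'=C_0\cL-\cH\]
are relatively ample. Fix also $k_0$ such that $k_0L$ is very ample and, for every subscheme $Z\subset X$ of length $m$, the sheaf $k_0L\otimes\cI_Z$ is globally generated with no higher cohomology. These numbers are independent of $\alpha$. As $\bigcup\sigma_i$ is flat over $\PP^1$,
\begin{equation}\label{nef}
k_0\cL-\sum\cE_i-uG\quad\text{is relatively nef.}
\end{equation}
Note also that for $\lambda\geq0$ the class $\gamma L-\lambda\sum\eps_iE_i$ is nef and big, of volume at least $|\mu|$, once $\gamma> C(\lambda\eps+|\mu|^{1/n})$.

\begin{lemma}\label{izumi}
\begin{enumerate}
\item[(a)] If $\Lambda$ is pulled back from a relatively ample class on $\cX_\alpha$ then $w_\Lambda(0)=0$. Moreover $0\le w_\cL(\mu)\le w_\cD(\mu)$.
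\item[(b)] If $\gamma\cL-\Lambda$ is the sum of a relatively nef class and a nonnegative combination of the $\cE_i$, then $w_\Lambda(\mu)\le C\gamma A$.
\item[(c)] $w_\cD(\mu)\le C(\eps+|\mu|^{1/n})A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Such a $\Lambda$ is tight, with no mass on exceptional divisors. By (V2), $\cL-w_\cD(\mu)G$ is tight with mass vector $\ge\mu$. Now use Lemma \ref{MA}.

(b) By (V2) and scaling it is enough to show that $w\le CA$ when $\cL-wG$ is tight. By (a), $w\geq0$. Tightness at $0$ gives effective $\R$-divisors $x\cX_{\alpha,0}+\Delta$ on $\cX_\alpha$, numerically equivalent to $\cL$ plus a multiple of the fibre, such that $x$ is arbitrarily small, $\Delta$ does not contain the central fibre, and $w_j\le x+v_j(\Delta)$. The restriction $\Delta|_X\equiv L$ has multiplicity at most $C$ everywhere, so $(X,C^{-1}\Delta|_X)$ is log canonical. Inversion of adjunction gives $v_j(\Delta)\le CA_j$.

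(c) Let $\gamma=C(\eps+|\mu|^{1/n})$. If $\gamma\ge1$ use (b). Otherwise write $\cD=(\gamma\cL-\sum\eps_i\cE_i)+(1-\gamma)\cL$, assign all of $\mu$ to the first summand in \eqref{subadd}, and use (a) and (b).
\end{proof}

\begin{lemma}\label{J}
Let $w\ge0$, and let $\hat\mu$ be the mass vector of $\hat B=\cL-wG$. Put $J(\Lambda)=\Phi(\Lambda)-\Phi(\Lambda-wG)$, and let $J$ and $J'$ be the value and the differential of this function at $\cL$. Then
\[0\le J\le\hat\mu\cdot w,\qquad J'(\cL)=(n+1)J-\hat\mu\cdot w,\]
\[M_X(\hat B)=A\cdot\hat\mu-J'(\cK)-S_0J,\qquad|J'(\cK)|+|J'(\cH)|\le CJ,\]
and for $0\le h\le1$
\begin{equation}\label{semiconvex}
J(\cL+h\cH)\ge J+hJ'(\cH)-Ch^2\,\hat\mu\cdot w.
\end{equation}
\end{lemma}
\begin{proof}
The first three statements follow from concavity, Euler's identity and \eqref{M}. The function $J(\Lambda)$ is unchanged by adding fibres to $\Lambda$. So we may assume that $\cL,\cH,\cH'$ are nef, with $\cH+\cH'=C_0\cL$, and that $\Phi=\vol/(n+1)$ near all the classes below.

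Take Fujita approximations of $\hat B$. They give $\cL=P+Z$ on higher birational models, with $P$ nef, $Z$ effective, $P^{n+1}\to\vol(\hat B)$ and $P^n\to\br{\hat B}$ \cite{BFJ1}. Then
\[(n+1)J=\lim\sum_{a=0}^nZ\cdot\cL^aP^{n-a},\qquad J'(\cH')=\lim\sum_{a=0}^{n-1}Z\cdot\cL^aP^{n-1-a}\cH',\]
and all terms are nonnegative. Hence $0\le J'(\cH')\le CJ$. The same holds for $\cH$ and $\cL$, which proves the fourth statement.

Let $\cH_x=h\cH+x\cH'$ with $0\le x\le h$. The class $P+\cH_x$ is nef and is $\hat B+\cH_x$ minus an effective divisor. So the derivative of $J$ at $\cL+\cH_x$ in the direction $\cH'$ is at most
\[\big((\cL+\cH_x)^n-(P+\cH_x)^n\big)\cdot\cH'=\sum_aZ\cdot(\cL+\cH_x)^a(P+\cH_x)^{n-1-a}\cH'.\]
Since $C_0h\cL-\cH_x$ is nef, in the limit this is at most $J'(\cH')+ChJ$. Integrating in $x$ and writing $e=1+C_0h$, we obtain
\[J(e\cL)-J(\cL+h\cH)\le hJ'(\cH')+Ch^2J.\]
On the other hand, by homogeneity and concavity of $\Phi$,
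\[J(e\cL)\ge e^{n+1}\big(J-(1-e^{-1})\hat\mu\cdot w\big)\ge J+C_0hJ'(\cL)-Ch^2\hat\mu\cdot w.\]
These two inequalities give \eqref{semiconvex}.
\end{proof}

\begin{lemma}\label{fan}
\begin{enumerate}
\item[(a)] The space of real 1-PS of a maximal torus containing $T$ is a finite union of rational simplicial cones on which all $\ell_i,k_i,d_{ii'}$ are linear. Up to conjugation, the cones and linear functions can be taken from a finite list depending only on $(X,L)$ and $m$. Moreover $d_{ii'}(\alpha)\le C\|\alpha\|_T$.
\item[(b)] Let $\alpha,\beta$ commute. The coefficients $x_j$ in $\cL_\alpha-\cL_\beta=\sum_{j\ge0} x_jG_j$ and the function $A^\alpha-A^\beta$ are bounded in absolute value by $C|\alpha-\beta|$. Also $A^\beta(v_\alpha)\ge|\alpha-\beta|/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Conjugate the torus to a fixed one, moving the points accordingly, and embed $X$ by $aL$ and by $aL+K_X$ for a fixed large $a$. Mumford weights are given by the least weight of $\alpha$ occurring in a vector representing $p_i$. The number $d_{ii'}$ is the least weight in $p_i\wedge p_{i'}$ minus those in $p_i$ and $p_{i'}$. Only finitely many sets of characters can occur. For the last claim, $d_{ii'}$ is unchanged when a 1-PS of $T$ is added to $\alpha$.

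(b) Near $t=0$ the two product configurations differ by $(\alpha-\beta)(t)$. Take a very ample linearised bundle and a basis of its sections consisting of common eigenvectors. The coefficients of the difference of its two extensions lie between the extreme weights of $\alpha-\beta$, and the extremes are attained on the two central fibres. Apply this to $aL$ and $aL+K_X$. Since $\cK_\alpha+\sum A^\alpha(v_j)G_j$ is independent of $\alpha$, we get the upper bounds. It also follows that, up to fibres, the tight class $\cL_\alpha$ is $\cL_\beta-wG$, where $w$ vanishes at $v_\beta$ and is at least $|\alpha-\beta|/C$ at $v_\alpha$. Lemma \ref{izumi}(b) gives the lower bound.
\end{proof}

We now recall the results on cscK metrics that we need. For the potential $\varphi_\beta$ of a product configuration put
\[J_\beta(\varphi)=\mathrm{E}(\varphi_\beta)-\mathrm{E}(\varphi)+\int(\varphi-\varphi_\beta)\,\mathrm{MA}(\varphi_\beta),\]
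where $\mathrm E$ is the Monge--Amp\`ere energy. This is at most a constant times the Darvas distance $d_1(\varphi,\varphi_\beta)$ \cite{BJ1}. For a tight class $\cL_\beta-wG$ it is the number $J$ of Lemma \ref{J}.

\begin{teo}\label{ytd}
Consider a polarised manifold with a torus $T$ of automorphisms.
\begin{enumerate}
\item[(a)] \emph{(\cite[Theorems A and B]{BJ3})} If there is a cscK metric, then for some $\sigma>0$ every $T$-invariant potential $\varphi$ of finite energy satisfies $M(\varphi)\ge\sigma\,d_1(\varphi,\mathcal P)$. Here $\mathcal P$ is the set of $T$-equivariant real product test configurations.
\item[(b)] \emph{(\cite{Li1}; see also \cite[Theorem C]{Tr})} Let $T$ be maximal. Suppose that for some $\sigma>0$ we have $M\ge\sigma\inf_\beta J_\beta$ on all $T$-equivariant models, where $\beta$ ranges over the rational 1-PS of $T$. Then there is a cscK metric.
\item[(c)] \emph{(\cite[Theorem B and Corollary A]{Tr})} The value of $M$ on a model is a limit of its values on ample test configurations.
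\end{enumerate}
\end{teo}

It is convenient to restate (a) and (b) in terms of $\Ent_\beta(B)=\sum_{j\ge0}A^\beta(v_j)\mu_j(B)$.

\begin{cor}\label{entropy}
\begin{enumerate}
\item[(a)] There is $\delta_0>0$, depending only on $(X,L)$ and $m$, such that $M_X(B)\ge\delta_0\inf_\beta\Ent_\beta(B)$ whenever $B_Y=L$. The infimum is over rational 1-PS commuting with $T$.
\item[(b)] Let $T$ be maximal. Then $c_1(D)$ contains a cscK metric if and only if, for some $\delta>0$, we have $M(B)\ge\delta\inf_\beta\Ent_\beta(B)$ whenever $B_Y=D$. Here the infimum is over rational 1-PS of $T$.
\end{enumerate}
\end{cor}
\begin{proof}
(a) We may assume that $B$ is tight. By Lemma \ref{J}, $\Ent_\beta(B)\le M_X(B)+CJ_\beta(\varphi_B)$ for every $\beta$. Rational product configurations are dense in $\mathcal P$, so Theorem \ref{ytd}(a) gives the inequality. Up to conjugacy there are finitely many possibilities for $T$, because a maximal torus has finitely many stabilisers on $X^m$. So $\delta_0$ is uniform.

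(b) The torus $T$ is maximal in $\Aut(Y,D)$. For $\beta$ in $T$ the sections $\sigma_i$ are disjoint, and the product configuration of $Y$ is the blowup of $\cX_\beta$ along them. Its log discrepancy function is $A^\beta(v)-(n-1)v(\cI)$, which lies between $A^\beta(v)/n$ and $A^\beta(v)$. Necessity now follows from the proof of (a) applied to $(Y,D)$, with constants depending on $(Y,D)$. Conversely, Lemmas \ref{izumi}(b) and \ref{J} for $(Y,D)$ bound $J_\beta$ by a multiple of $\Ent_\beta$, so Theorem \ref{ytd}(b) applies.
\end{proof}

\section{Reduction to the collision points}\label{reduction}

Fix $\alpha$ and a model as above, and put
\[B(\mu)=\cD-w_\cD(\mu)G,\qquad M(\mu)=M(B(\mu)).\]
By Lemmas \ref{concave} and \ref{MA}, every class $B$ with $B_Y=D$ and mass vector $\mu$ has $M(B)=M(\mu)$. Decreasing $\mu$ means moving mass to $v_\alpha$. One way to do this is to let $\mu^z$, for $z\ge0$, be the mass vector of $B(\mu)+z\sum_{j\ge1}G_j$.

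\begin{lemma}\label{slide}
\begin{enumerate}
\item[(a)] $\mu^z$ is continuous and nonincreasing in $z$, and $\mu^z_j=0$ for $z>CA_j$.
\item[(b)] $\Phi(B(\mu^z))-\Phi(B(\mu))=\int_0^z|\mu^x|\,dx$, and
\[|\br{B(\mu^z)}\cdot\cE_i-\br{B(\mu)}\cdot\cE_i|\le n\eps^{n-1}z.\]
\item[(c)] If $x\le z$ and $2^n|\mu^x|\le D^n$, then
\[(z-x)|\mu^z|\le C(\eps+|\mu^x|^{1/n})\,A\cdot(\mu^x-\mu^z).\]
\end{enumerate}
\end{lemma}
\begin{proof}
The class in question is $B(\mu)-zG_0+z\cY_0$, so monotonicity follows from (V2). For $z>CA_j$ it is $\cD$ plus a divisor which is exceptional over $\cX_\alpha$ and has positive coefficient at $\Gamma_j$, by Lemma \ref{izumi}. So it is not tight at $j$, which proves (a). It is tight at $0$, so subtracting its negative part gives $B(\mu^z)$. Thus (b) follows from Lemma \ref{concave} and (V4).

By (b), the left side of (c) is at most $\Phi(B(\mu^z))-\Phi(B(\mu^x))$. Lemma \ref{key}, with $\Lambda=\cD$, $K=0$, $\lambda=1$ and $c=2$, bounds this by $(\mu^x-\mu^z)\cdot w_\cD(2^n\mu^x)$. Now use Lemma \ref{izumi}(c).
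\end{proof}

\begin{lemma}\label{small}
There are $\eta_1,C_1>0$, depending only on $(X,L)$ and $m$, with the following property. If $|\mu|\le\eta_1$, there is $0\le\mu^*\le\mu$ such that
\begin{equation}\label{reduced}
|\mu^*|\le C_1\eps^n,\qquad\mu_j^*=0\ \text{ unless }\ A_j<\Big(n-1+\frac1m\Big)u_j,
\end{equation}
and $M(\mu)-M(\mu^*)\ge\frac1{2mn}A\cdot(\mu-\mu^*)$. This remains true if $S$ is replaced in \eqref{M} by any number of absolute value at most $|S_0|+1$.
\end{lemma}
\begin{proof}
Suppose first that $|\mu|>C_1\eps^n$, where $C_1\ge1$. Choose $z$ with $|\mu^z|=|\mu|/2$, and put $\nu=\mu-\mu^z$. Apply Lemma \ref{key} with $\Lambda=\cD$, $K=\cK$, $\lambda=\lambda_0+\gamma$ and $c=\lambda+S/n$, where $\gamma=C|\mu|^{1/n}\le1$. Then
\[\Theta=\cH+\Big(\gamma\cL-\lambda\sum\eps_i\cE_i\Big),\]
so $w_\Theta(c^n\mu)\le C\gamma A$ by \eqref{subadd} and Lemma \ref{izumi}. The terms involving $\cE_i$ in \eqref{M} are controlled by Lemma \ref{slide}(b) and (c). We obtain
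\[M(\mu)-M(\mu^z)\ge\Big(1-C|\mu|^{1/n}-C\big(\eps^n/|\mu|\big)^{\frac{n-1}n}\Big)A\cdot\nu\ge\tfrac12A\cdot\nu\]
for $\eta_1$ small and $C_1$ large. After finitely many such steps we may assume $|\mu|\le C_1\eps^n$.

Now let $\mu^*$ be obtained from $\mu$ by setting to zero the entries with $A_j\ge(n-1+\frac1m)u_j$, and put $\nu=\mu-\mu^*$. Apply Lemma \ref{key} with $K=\cK+(n-1)\sum\cE_i$, $\lambda=\lambda_0+(n-1)k_0+\gamma$, $c=\lambda+S/n$ and $\gamma=C\eps$. This time
\[\Theta=\Theta_1+\Big(\gamma\cL-\lambda\sum\eps_i\cE_i\Big),\qquad\Theta_1=\cH+(n-1)\Big(k_0\cL-\sum\cE_i\Big).\]
By \eqref{nef} the class $\Theta_1-(n-1)uG$ is tight, so $w_{\Theta_1}(0)\le(n-1)u$. Hence $w_\Theta(c^n\mu)\le(n-1)u+C\eps A$, and
\[M(\mu)-M(\mu^*)\ge\nu\cdot\big(A-(n-1)u-C\eps A\big)\ge\Big(\frac1{mn}-C\eps\Big)A\cdot\nu.\qedhere\]
\end{proof}

To reach the range $|\mu|\le\eta_1$ we must choose $\alpha$ well and use the stability of $X$. For a class $B$ with $B_Y=D$ and a small number $\eta_0>0$, define the truncated entropy
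\[\rho(\beta)=\min\Big\{\sum_{j\ge0}A^\beta(v_j)\xi_j:\ 0\le\xi_j\le\mu_j(B),\ \sum_{j\ge0}\xi_j\ge D^n-\eta_0\Big\}.\]
It depends only on $\beta$ and on the measure of $B$.

\begin{lemma}\label{large}
There are $\eta_0,\delta_1>0$, depending only on $(X,L)$ and $m$, with the following property. If $B$ has mass vector $\mu$, there is $0\le\mu'\le\mu$ with $|\mu'|\le\eta_1$ and
\[M(\mu)-M(\mu')\ge\delta_1A\cdot(\mu-\mu')-\delta_0\big(\rho(\alpha)-\inf_\beta\rho(\beta)\big).\]
\end{lemma}
\begin{proof}
We use small parameters $\eta_0$, $h$ and $\eta\le\eta_1$. They are chosen in this order, and $\eps$ is small in terms of all three. The constants $C$ do not depend on them. If $|\mu|\le\eta$ take $\mu'=\mu$. Otherwise let $\mu'=\mu^z$, where $|\mu^z|=\eta$, and put $\nu=\mu-\mu'$.

\emph{Step 1.} We claim that
\begin{equation}\label{time}
z\eta\le\Phi(B(\mu'))-\Phi(B(\mu))\le CA\cdot\nu.
\end{equation}
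By Lemma \ref{slide}(a), $\int_0^z|\mu^x-\mu'|\,dx\le CA\cdot\nu$. The middle term of \eqref{time} is $z\eta$ plus this integral, so it suffices to bound $z\eta$. Let $x_0\geq0$ be the first time at which $|\mu^{x_0}|\le2\eta$. The integral is at least $x_0\eta$, and $(z-x_0)\eta\le CA\cdot\nu$ by Lemma \ref{slide}(c). This proves the claim.

\emph{Step 2.} Define $y\geq1$ by
\[y^n=\vol(L+h\cH_Y)/V=1+h(n\lambda_0+S_0)+O(h^2).\]
Apply Lemma \ref{key} with $\Lambda=\cD$, $K=\cK$, $\lambda=\lambda_0+h^{-1}+h$ and $c=y/h$. Then $n(c-\lambda)=S+O(h)$ and
\[\Theta=h^{-1}(\cL+h\cH)+\Big(h\cL-\lambda\sum\eps_i\cE_i\Big).\]
On $Y$ the first summand has volume $c^nV$. The second is nef of volume at least $c^n\eta$, since $\eta$ and $\eps$ are small in terms of $h$. So \eqref{subadd} and Lemma \ref{izumi} give
\[w_\Theta(c^n\mu(\tau))\le h^{-1}w_{\cL+h\cH}(y^n\tau\nu)+ChA,\qquad w_\cD(\mu(\tau))\ge w_\cL(\tau\nu)\geq0.\]
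By \eqref{time}, replacing $n(c-\lambda)$ by $S$ costs at most $ChA\cdot\nu$. By \eqref{time} and Lemma \ref{slide}(b), the terms involving $\cE_i$ cost at most $C\eps^{n-1}\eta^{-1}A\cdot\nu\le hA\cdot\nu$. Therefore
\[M(\mu)-M(\mu')\ge(1-Ch)A\cdot\nu+Q,\]
where
\[Q=(\lambda_0+h^{-1})g_\cL(\nu)-h^{-1}y^{-n}g_{\cL+h\cH}(y^n\nu).\]

\emph{Step 3.} Let $w=w_{\cL+h\cH}(y^n\nu)$, so that $0\le w\le CA$, and use the notation of Lemma \ref{J}. By (V2),
\begin{equation}\label{hat}
\hat\mu\le y^n\nu,\qquad V-|\hat\mu|\le y^n(V-|\nu|).
\end{equation}
In particular $J\le\hat\mu\cdot w\le CA\cdot\nu$. By \eqref{legendre} we have $g_\cL(\nu)\ge\nu\cdot w-J$ and $g_{\cL+h\cH}(y^n\nu)=y^n\nu\cdot w-J(\cL+h\cH)$. So Lemma \ref{J} gives
\begin{align*}
Q&\ge\lambda_0(\nu\cdot w-J)+h^{-1}\big(y^{-n}J(\cL+h\cH)-J\big)\\
&\ge\lambda_0(\nu\cdot w-J)+J'(\cH)-(n\lambda_0+S_0)J-ChA\cdot\nu\\
&=\lambda_0(\nu-\hat\mu)\cdot w-J'(\cK)-S_0J-ChA\cdot\nu.
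\end{align*}
By \eqref{hat}, $(\nu-\hat\mu)\cdot w\ge-ChA\cdot\nu$. Thus
\begin{equation}\label{P}
M(\mu)-M(\mu')\ge U-ChA\cdot\nu,\qquad U=A\cdot\nu-J'(\cK)-S_0J.
\end{equation}

\emph{Step 4.} We bound $U$ below in two ways. First, by \eqref{hat}, the measures of $\hat B$ and $B$ have a common part of mass at least $D^n-\eta-Ch\ge D^n-\eta_0$. Indeed $y^{-n}\hat\mu\le\min(\mu,\hat\mu)$ has mass at least $|\mu|-\eta-Ch$, and $\mu_0(\hat B)\ge\mu_0(B)-Ch$. So $\Ent_\beta(\hat B)\ge\rho(\beta)$ for every $\beta$. By Corollary \ref{entropy}(a),
\begin{equation}\label{first}
U=M_X(\hat B)+A\cdot(\nu-\hat\mu)\ge\delta_0\inf\rho-ChA\cdot\nu.
\end{equation}

Second, the definition of $\rho(\alpha)$ gives $\nu=\nu_1+\nu_2$ with $\nu_1,\nu_2\geq0$, $A\cdot\nu_1\le\rho(\alpha)$ and $|\nu_2|\le\eta_0$. Then $\nu_1\cdot w\le C\rho(\alpha)$. By \eqref{legendre} and Lemma \ref{izumi},
\[4\nu_2\cdot w-J\le g_\cL(4\nu_2)\le4\nu_2\cdot w_\cL(4\nu_2)\le C\eta_0^{1/n}A\cdot\nu.\]
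Since $J\le2\nu\cdot w$, it follows that $J\le C\rho(\alpha)+C\eta_0^{1/n}A\cdot\nu$. Now $U\ge A\cdot\nu-CJ$, so we can fix $\eta_0$ and a constant $C_2$ such that
\begin{equation}\label{second}
U\ge\tfrac12A\cdot\nu-C_2\rho(\alpha).
\end{equation}
Average \eqref{first} and \eqref{second} with weights proportional to $C_2$ and $\delta_0$, insert the result in \eqref{P}, and take $h$ small. This proves the lemma with $\delta_1=\delta_0/(4C_2+4\delta_0)$.
\end{proof}

\section{The weight of a one-parameter subgroup}\label{weight}

Choose a local datum at each point of $Z_0$, and a model containing all their valuations. Put $w_j=0$ on the other components. We call $B=\cD-wG$ a \emph{local class}.

\begin{lemma}\label{formula}
The limit $R=R_q$ attached to each local datum exists and is $C^1$ in the $\eps_i$ and $w_j$. For a local class,
\[M(B)=F(\alpha)-\sum_q\Big((n-1)\sum_i\frac{\partial R_q}{\partial\eps_i}+\sum_jA_j\frac{\partial R_q}{\partial w_j}-SR_q\Big).\]
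Its mass vector $\mu$ satisfies $|\mu|\le C\sqrt\eps$, and $\mu_j=0$ if $w_j=0$.
\end{lemma}
\begin{proof}
Let $\pi:\cX_\alpha\to\PP^1$ be the projection. The local ideals $\fa_r$ define an ideal sheaf on $\cX_\alpha$, equal to $\bigcap\cI_i^{\lceil r\eps_i\rceil}$ away from $t=0$, and
\[\Phi(B)=\lim\frac{n!}{r^{n+1}}\deg\pi_*(r\cL\otimes\fa_r).\]
(To make $r\cL$ integral, add a rational multiple of the fibre and subtract its contribution afterwards.) We have $\fa_r\supset\cI^{r'}$, where $r'=\lceil2\sqrt\eps\,r\rceil$. For small $\eps$, Fujita vanishing on the blowup of $\cI$ gives $R^1\pi_*(r\cL\otimes\cI^{r'})=0$ for large $r$. Since $\bigcup\sigma_i$ is finite over $\PP^1$, it follows that $\pi_*(r\cL)\to\pi_*(r\cL\otimes\cO/\fa_r)$ is onto.

Compare $\cO/\fa_r$ with $\bigoplus\cO/\cI_i^{\lceil r\eps_i\rceil}$ by the maps $e_r$. Each summand is filtered by symmetric powers of the conormal bundle of $\sigma_i$, which has rank $n$ and degree $k_i$. Additivity of degrees gives
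\begin{equation}\label{Phi}
\Phi(B)=\frac{\cL^{n+1}}{n+1}-\sum_i\Big(\eps_i^n\,\cL\cdot\sigma_i+\frac{\eps_i^{n+1}k_i}{n+1}\Big)+\sum_qR_q.
\end{equation}
The argument applies equally to nearby values of the $\eps_i$ and $w_j$, and with $\cL$ replaced by $\cL+x\cK$ for small rational $x$. Applied to the points with a single limit $q$, it shows that each $R_q$ exists and is $C^1$. Now differentiate \eqref{Phi} and substitute in \eqref{M}, using $\cL^{n+1}=\cL^n\cdot\cK=0$. This gives the formula for $M(B)$.

By (V2) and \eqref{nef},
\[\mu_0(B)\ge\mu_0\Big(\cL-\sqrt\eps\big(\textstyle\sum\cE_i+uG\big)\Big)\ge(1-k_0\sqrt\eps)^nV,\]
so $|\mu|\le C\sqrt\eps$. If $w_j=0$ then $\mu_j(B)\le\mu_j(\cL)=0$.
\end{proof}

Thus $W(\alpha)$ is the infimum of $M$ over local classes. Let $d_q$ be the largest $d_{ii'}$ among the points with limit $q$, or $0$ if there is only one such point.

\begin{lemma}\label{local}
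Let $\mu^*$ satisfy \eqref{reduced}. If $\mu_j^*>0$, then $v_j$ is centred at a point $q$ where $Z_0$ is not curvilinear, and $A_j\le Cd_q$. Moreover $M(\mu^*)=M(\cD-wG)$ for a local class with mass vector $\mu^*$, such that $w$ vanishes outside the support of $\mu^*$, and $w\le C\eps A$ and $w\le C\eps u$. Consequently
\begin{equation}\label{Winf}
W(\alpha)=\inf\{M(\mu):|\mu|\le\eta_1\},
\end{equation}
where the infimum is taken over all models.
\end{lemma}
\begin{proof}
If $\mu_j^*>0$ then $u_j>0$, so $v_j$ is centred at a point $q$ of $Z_0$. A curvilinear ideal $(z_1^e,z_2,\dots,z_n)$ with $e\le m$ has log canonical threshold $n-1+1/e$. So if $Z_0$ were curvilinear at $q$, inversion of adjunction would give $A_j\ge(n-1+\frac1m)u_j$, contrary to \eqref{reduced}. In particular $m\ge2$.

We have $v_j(\cI_i)\le A_j/n$ for every $i$. Also $\min(v_j(\cI_i),v_j(\cI_{i'}))\le d_{ii'}$, because $t^{d_{ii'}}\in\cI_i+\cI_{i'}$. Hence $u_j\le\sum_iv_j(\cI_i)\le A_j/n+md_q$. Together with $A_j<(n-\frac12)u_j$ this gives $A_j\le Cd_q$.

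By Lemma \ref{izumi}, $0\le w_\cD(\mu^*)\le C\eps A$. By Lemma \ref{concave} we may replace its entries outside the support of $\mu^*$ by zero. The remaining ones satisfy $w_j\le C\eps u_j\le\sqrt\eps\,u_j$, so we obtain a local class. Lemma \ref{small} now gives $M(\mu)\ge W(\alpha)$ whenever $|\mu|\le\eta_1$. The opposite inequality in \eqref{Winf} follows from Lemma \ref{formula}.
\end{proof}

By \eqref{Winf}, $W$ is homogeneous, so it is defined on rational 1-PS.

\begin{proof}[Proof of Theorem \ref{main}]
Let $B$ be any class with $B_Y=D$, and let $\zeta>0$. Choose a rational $\alpha$ with $\delta_0(\rho(\alpha)-\inf\rho)\le\zeta$. Lemmas \ref{large}, \ref{small} and \ref{local} give $\mu^*\le\mu$ satisfying \eqref{reduced} and
\begin{equation}\label{final}
M(B)\ge W(\alpha)+\delta_2A\cdot(\mu-\mu^*)-\zeta,\qquad\delta_2=\min\Big(\delta_1,\frac1{2mn}\Big).
\end{equation}

(i) If $W\ge0$ then $M\ge0$ by \eqref{final}, so $(Y,D)$ is K-semistable. The converse follows from Theorem \ref{ytd}(c) and Lemma \ref{formula}.

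(ii) Suppose $W\ge\delta\|\cdot\|_T$. By Lemmas \ref{local} and \ref{fan}(a), $A\cdot\mu^*\le C\|\alpha\|_T$. By Lemma \ref{fan}(b), with $\beta$ ranging over the rational 1-PS of $T$,
\[\inf_\beta\Ent_\beta(B)\le A\cdot\mu+C\|\alpha\|_T\le A\cdot(\mu-\mu^*)+C\|\alpha\|_T.\]
So \eqref{final} gives $M(B)+\zeta\ge\min(\delta_2,\delta/C)\inf_\beta\Ent_\beta(B)$. Let $\zeta\to0$ and apply Corollary \ref{entropy}(b).

Conversely, suppose there is a cscK metric. A local class $B$ for $\alpha$ has mass at least $V/2$ at $v_\alpha$. So $\Ent_\beta(B)\ge\|\alpha\|_T/C$ for all $\beta$ in $T$, by Lemma \ref{fan}(b). Corollary \ref{entropy}(b) gives $M(B)\ge\delta\|\alpha\|_T/C$, and we take the infimum over $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collision}]
Let $\kappa_q^0$ be the expression in \eqref{kappa} for the empty datum. Take any datum at $q$ and the empty one elsewhere, and apply Lemmas \ref{small} and \ref{local} to the corresponding class. Masses only decrease. So we obtain a local class $B=\cD-wG$, with no larger value of $M$, whose datum is again concentrated at $q$ and has $w_j\le C\eps d_q$.

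If $Z_0$ is curvilinear at $q$ then $w=0$, so $\kappa_q=\kappa_q^0$. In general we compare $B$ with $\cD$ using \eqref{M}. The terms involving $\cK$ agree, by \eqref{Phi}. Those involving $\cE_i$ differ by at most $C\eps^nd_q$, by (V4). By concavity $0\le\Phi(\cD)-\Phi(B)\le\mu^*\cdot w\le C\eps^{n+1}d_q$. Hence
\begin{equation}\label{k0}
\kappa_q^0\le\kappa_q\le\kappa_q^0+C\eps^nd_q.
\end{equation}
In (i) and (ii) below, $R$ refers to the empty datum, for which $e_r$ is injective.

(i) Lift $n-1$ equations of $Z_0$ with independent differentials to elements of $\cI$. This gives formal coordinates in which $\sigma_i=\{z_1=x_i(t),\ z_2=\dots=z_n=0\}$, with $\ord_t(x_i-x_{i'})=d_{ii'}$. For divisible $r$ the map $e_r$ splits according to the monomials in $z_2,\dots,z_n$. A monomial of degree $e$ contributes Hermite interpolation in $z_1$ at the $x_i$, with multiplicities $(r\eps_i-e)_+$. By the confluent Vandermonde determinant its cokernel has length $\sum d_{ii'}(r\eps_i-e)_+(r\eps_{i'}-e)_+$. So a pair with weights $a\ge b$ contributes to $R$ the amount
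\[d_{ii'}\,n(n-1)\int_0^b(a-x)(b-x)x^{n-2}dx=d_{ii'}\,b^n\Big(a-\frac{n-1}{n+1}b\Big).\]
Applying $(n-1)(\partial_a+\partial_b)-S$ gives $d_{ii'}f(a,b)$.

(ii) Increasing an $\eps_i$, or adding a point, gives a cokernel which surjects onto the old one. So $\partial R/\partial\eps_i\ge0$, and $R\ge\frac2{n+1}d_{ii'}\min(\eps_i,\eps_{i'})^{n+1}$ by the computation for two points. As $R$ is homogeneous of degree $n+1$, we get $\kappa_q^0\ge((n^2-1)/\eps-S)R$. This gives the lower bound.

Since $t^{2ed_{ii'}}\in\cI_i^e+\cI_{i'}^e$, the cokernel of $e_r$ is killed by a power of $t$ with exponent at most $Cr\eps d_q$. Increasing $\eps_i$ by a small $x$ enlarges it by a module with at most $Cr^n\eps^{n-1}x$ generators over $\C[t]_{(t)}$, for large $r$. Therefore $\partial R/\partial\eps_i\le C\eps^nd_q$ and $R\le C\eps^{n+1}d_q$. Now use \eqref{k0}.

(iii) We first show that $|W(\alpha)-W(\beta)|\le C|\alpha-\beta|$. Work on a model adapted to both 1-PS. Let $B^\alpha=B(\mu)$, with $|\mu|\le\eta_1$. Move all its mass at $v_\alpha$ to $v_\beta$, and let $B^\beta=\cD_\beta-wG$ be the tight class with the new measure, normalised by $w=0$ at $v_\beta$. By \eqref{Winf}, $M(B^\beta)\ge W(\beta)$.

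Write $B^\alpha-B^\beta=\sum_{j\geq0} x_jG_j$. Apply the last statement of Lemma \ref{MA} with each of the two central fibres as $G_0$. It shows that $x_j$ is least at $v_\alpha$ and greatest at $v_\beta$. At these two valuations $|x_j|\le C|\alpha-\beta|$, by Lemmas \ref{izumi} and \ref{fan}(b). So this bound holds for all $j$.

Now use \eqref{M}, relative to $\alpha$, for both classes. The entropy terms differ by at most $VA^\alpha(v_\beta)$, and the values of $\Phi$ by at most $V\max|x_j|$. The remaining terms are controlled by (V4), because $\cK=\lambda_0\cL-\cH$, and up to fibres $\cL$ and $\cH$ are positive multiples of horizontal prime divisors (take $\lambda_0$ rational). Thus $M(B^\beta)\le M(B^\alpha)+C|\alpha-\beta|$, which proves the claim. By Lemma \ref{fan}(a) the same bound holds for $F$, and hence for $\kappa$.

To gain the factor $\eps^n$ we rescale. Lemmas \ref{small}, \ref{formula} and \ref{local}, and the argument just given, hold with $S$ regarded as a free parameter, $|S|\le|S_0|+1$. By Lemma \ref{local}, $\kappa$ is unchanged if the constraint $w\le\sqrt\eps\,u$ is replaced by the scale invariant constraint $w\le C\eps u$. Since $R$ is homogeneous in the $\eps_i$ and $w_j$,
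\[\kappa(\alpha;\eps_i,S)=a^n\,\kappa(\alpha;\eps_i/a,aS)\qquad\text{for }\eps/\eps_0<a\le1.\]
Letting $a\to\eps/\eps_0$ proves (iii).
\end{proof}

\begin{lemma}\label{testconf}
If $Z_0$ is curvilinear, then $W(\alpha)$ is the value of $M$ on a normal ample test configuration for $(Y,D)$. For $T$ maximal, this is a product only if $\alpha$ lies in $T$.
\end{lemma}
\begin{proof}
We have seen that $W(\alpha)=M(\cD)$. In the coordinates above, $\fa_r$ is generated by the products of $\prod(z_1-x_i)^{e_i}$ with monomials of degree $e$ in $z_2,\dots,z_n$, where $e+e_i\ge r\eps_i$. So $\bigoplus\fa_r$ is finitely generated, by Gordan's lemma. Its Proj over $\cX_\alpha$ is normal.

Since $\fa_r\supset\cI^{\lceil r\eps\rceil}$, the class $k_0\eps\cL+\cO(1)$ has relative stable base locus over $\bigcup\sigma_i$, where it is relatively ample. So it is relatively nef, and $\cL+\cO(1)$ is relatively ample. The latter has the same sections as $\cD$, hence the same value of $M$. The central fibre is $T\times\C^*$-equivariantly birational to $X$, with $\C^*$ acting by $\alpha$. If it is isomorphic to $(Y,D)$, then $T$ and $\alpha$ generate a torus of dimension at most $\dim T$.
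\end{proof}

\begin{proof}[Proof of Corollary \ref{null}]
Use the cones of Lemma \ref{fan}(a). If the cycle is unstable then, taking $T$ trivial, $\Ch<0$ at some generator. There $W\le F<0$ for small $s$, so $(Y,D)$ is K-unstable.

Suppose the cycle is semistable. Write a rational element of a cone as $\alpha=\alpha_0+\alpha_1$, where $\alpha_0$ collects the generators of Chow weight zero. Then $\Ch(\alpha_1)\ge c|\alpha_1|$, with $c>0$ depending only on $X$, $L$ and the $a_i$. By \eqref{F} and Theorem \ref{collision}(iii),
\[W(\alpha)\ge W(\alpha_0)+cs^{n-1}|\alpha_1|\]
for small $s$. This proves the first statement.

Under the curvilinear hypothesis, $W$ is linear on the faces where $\Ch=0$, by Theorem \ref{collision}(i). Suppose it is nonnegative at their generators and vanishes only at those lying in $T$. As the list of cones is finite, $W\ge\delta\|\cdot\|_T$ on these faces, and a cscK metric exists. K-polystability implies this condition, by Lemma \ref{testconf}. Finally, a cscK manifold is K-polystable \cite{BDL}.
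\end{proof}

\begin{proof}[Proof of Corollary \ref{equal}]
Let $\eps_i=s$, and let $\alpha$ have Chow weight $\sum\ell_i=0$. If $n=2$ then $F(\alpha)=-\frac13Ss^3\sum k_i$. In the second case $\cK\equiv-\frac{S_0}n\cL$, because $\cL^n\cdot\cK=0$, and so $F(\alpha)=0$. Suppose $(Y,D)$ is K-polystable, so that the cycle is semistable. By Theorem \ref{collision}(ii), a generator of Chow weight zero producing a collision would have $W\le O(s^{n+1})-s^n<0$. This is impossible. By linearity no 1-PS of Chow weight zero produces a collision, and Corollary \ref{null} gives a cscK metric.

In the second case $W\le0$ whenever $\Ch=0$, with equality for $\alpha$ in $T$. So by Corollary \ref{null} a cscK metric exists exactly when the cycle is semistable and every 1-PS of Chow weight zero commuting with $T$ lies in $T$. This condition implies that a lift of $(p_1,\dots,p_m)$ to the affine cone is fixed by $T$ and has closed orbit under its centraliser. By Luna's criterion \cite{Lu} the cycle is then polystable. Conversely, if it is polystable and $\Ch(\alpha)=0$, the limit under $\alpha$ lies in the same orbit and is fixed by $T$ and $\alpha$. Maximality of $T$ forces $\alpha$ to lie in $T$.
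\end{proof}

\end{document}
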